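# Rigid codes, local-global limits, and the weak Pinsker property

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every countable nonamenable group we construct a mixing finite-valued process that can be modelled on every sofic approximation, is not a limit of factors of i.i.d., and has no nontrivial Bernoulli direct factor. It follows that the Bernoulli shift of a finitely generated nonamenable group is never a local-global limit of finite graphs, and that the weak Pinsker property characterizes amenability among infinite sofic groups. On the $d$-regular tree, for every $d\ge3$, the construction gives a universal process that is not a limit of factors of i.i.d. This answers a question of Backhausz and Szegedy.

## 1. Introduction

### Two problems

**Local-global limits.** A sequence of finite graphs converges *locally-globally* to a graphing if the sets of neighbourhood statistics of its vertex colourings converge to those of the measurable colourings of the graphing [HLS]. The measurable colourings of a Bernoulli graphing are the factors of i.i.d. So a sequence converging to one has no colourings beyond those that local algorithms can imitate.

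A locally convergent hyperfinite sequence of growing graphs converges to a Bernoulli graphing [HLS, Ele]. Hatami, Lovász and Szegedy asked how to construct a non-hyperfinite sequence that does so. The following was known.

- Random $d$-regular graphs do not converge to the Bernoulli graphing of the $d$-regular tree $T_d$ when $d$ is large (Gamarnik and Sudan [GS]; see also Rahman and Virág [RV]). This does not exclude other graph sequences or small degrees.
- The Bernoulli shift of $\Gamma_1\times\Gamma_2$ is not a local-global limit if $\Gamma_1$ is an infinite Kazhdan group and $\Gamma_2$ is finitely generated and not locally embeddable into finite groups (Kun and Thom [KT]).

Thornton [Tho, §3] lists the question as open even for the Bernoulli shift of the free group $F_2$.

Backhausz and Szegedy call an $\operatorname{Aut}(T_d)$-invariant process *universal* if every sequence of finite $d$-regular graphs converging locally to $T_d$ has colourings that converge locally to the process. They asked whether every universal process is a weak limit of factors of i.i.d. [BS, Question 1, first part].

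**The weak Pinsker property.** An action has this property if, for every $\delta>0$, it is isomorphic to the product of a Bernoulli shift and an action of entropy less than $\delta$. Austin [Aus] proved it for all free ergodic actions of infinite amenable groups. Two families of counterexamples were known.

- Bowen [Bow3] treated free groups of sufficiently large rank.
- Austin, Bowen and Shriver [ABS] treated the free product of $d$ copies of $\mathbb Z/k\mathbb Z$, for $k>d\ge3$. Their examples have completely positive entropy, have no nontrivial Bernoulli direct factor, and are not weakly contained in a Bernoulli shift.

Both results use sofic approximations drawn from a random model specific to the group.

### Results

Let $\Gamma$ be a countable group with identity $o$. It acts on $\mathcal A^\Gamma$ by $(\gamma X)_g=X_{\gamma^{-1}g}$.

Given a sofic approximation $\Sigma=(\sigma_n:\Gamma\to\operatorname{Sym}(V_n))$, write $v\cdot g=\sigma_n(g)^{-1}v$. The *empirical measure* of $X\in\mathcal A^{V_n}$ is the law of $(X_{v\cdot g})_{g\in\Gamma}$ for a uniform $v\in V_n$. For finite $\mathcal A$, the sofic entropy of an invariant measure $\mu$ is

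$$h_\Sigma(\mu)=\inf_{\mathcal O}\ \limsup_n\frac1{|V_n|}\log\#\{X\in\mathcal A^{V_n}\text{ with empirical measure in }\mathcal O\},$$

where $\mathcal O$ ranges over weak neighbourhoods of $\mu$. It is an isomorphism invariant [Bow1].

**Theorem A.** *Let $\Gamma$ be a countable nonamenable group. There are a finite set $\mathcal A$ and an invariant probability measure $\mu$ on $\mathcal A^\Gamma$, with essentially free and mixing action, such that:*

1. *$h_\Sigma(\mu)>0$ for every sofic approximation $\Sigma$ of $\Gamma$, and every such $\Sigma$ has labellings whose empirical measures converge to $\mu$;*
2. *$\mu$ is not a weak limit of factors of i.i.d.;*
3. *if $(\mathcal A^\Gamma,\mu)\cong Y\times Y'$ and $Y'$ is a factor of a Bernoulli shift, then $Y'$ is trivial.*

**Corollary 1.** *A nontrivial Bernoulli shift of a finitely generated nonamenable group is not a local-global limit of finite labelled graphs.*

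**Corollary 2.** *Let $\Sigma$ be a sofic approximation of a countably infinite group $\Gamma$. Then $\Gamma$ is amenable if and only if all its free ergodic actions have the weak Pinsker property with respect to $h_\Sigma$.*

The next theorem concerns graphs with no edge labels.

**Theorem B.** *For every $d\ge3$ there is a finite-valued universal process on $T_d$ that is not a weak limit of factors of i.i.d. In particular, no sequence of finite $d$-regular graphs converges locally-globally to the Bernoulli graphing of $T_d$.*

For odd $d$, Section 7 gives an elementary witness to the last statement: the Lights Out puzzle. We do not treat Bernoulli graphings of arbitrary unimodular graphs, and we do not claim that $\mu$ has completely positive entropy.

### Method

Our use of long generators is related to an idea of Gerencsér and Harangi [GH]. They view $T_d$ as a Cayley graph and replace its generators by many elements of length $k$. A bound on the dependence between neighbours then becomes a bound that tends to zero with $k$, uniformly over all factors of i.i.d. They also apply correlation bounds to indicator functions in order to control finite-valued processes.

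We take two similar steps for rare events. After passing to long generators, a sparse random set has only a tiny fraction of its neighbours inside itself (Lemma 1). On the graph of long generators we place an expander code in the sense of [Tan, SS]. Two codewords cannot differ on such a set. The resampling argument of [GS] then shows that a codeword cannot depend on i.i.d. noise. The use of separated solution sets to exclude Bernoulli direct factors comes from [Bow3, ABS].

To model the code on *every* finite approximation, we give it random coefficients. Each vertex stores its coefficients in its own part of the codeword, so they are as rigid as the rest of the solution.

## 2. Long generators and sparse sets

Let $\lambda$ be the left regular representation and put $\rho=10^{-4}$. We choose a list $s_1,\dots,s_D\in\Gamma$, with $D\ge400$ and repetitions allowed, such that

$$\Big\|\frac1D\sum_{i=1}^D\lambda(s_i)\Big\|\le\rho.\tag{1}$$

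We treat two cases in parallel.

**(G)** $\Gamma$ is any countable nonamenable group. By Kesten's theorem [Kes], some finite symmetric set has averaging operator of norm less than $1$. List all words of length $k$ in this set, with $k$ large.

**(T)** $\Gamma$ is the free product of $d$ copies of $\mathbb Z/2\mathbb Z$, with Cayley graph $T_d$. List all $D=d(d-1)^{k-1}$ elements of length $k$. The norm in (1) is that of the averaging operator over spheres of radius $k$. It is at most $(k+1)(d-1)^{-k/2}$ (see the computation in [BSV, §3]), so (1) holds for large $k$.

Call a probability-preserving action of $\Gamma$ *localized* if its space of mean-zero $L^2$ functions has an orthogonal decomposition

$$L^2_0=\bigoplus_Z\mathcal H_Z,\qquad \gamma\mathcal H_Z=\mathcal H_{\gamma Z},$$

indexed by the nonempty finite sets $Z\subset\Gamma$.

Bernoulli shifts are localized: let $\mathcal H_Z$ be the closed span of products of mean-zero functions, one for each coordinate in $Z$. A product of two localized actions is localized: assign $\mathcal H_Z\otimes\mathcal H'_{Z'}$ to $Z\cup Z'$, with the constants indexed by $\emptyset$.

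The following lemma extends the standard spectral bound for Bernoulli shifts (see [LN]).

**Lemma 1.** *A localized action is mixing. If a random set $U\subset\Gamma$ is a factor of a localized action and has density $p=\mathbb P(o\in U)$, then*

$$\frac1D\sum_i\mathbb P(o\in U,\ s_i\in U)\le p(\rho+p).$$

*Proof.* For $\varphi=\sum_Z\varphi_Z\in L^2_0$, define $\xi\ge0$ on $\Gamma$ by $\xi(g)^2=\sum_{Z\ni g}\|\varphi_Z\|^2/|Z|$. Then $\|\xi\|_2=\|\varphi\|$. By Cauchy–Schwarz,

$$|\langle\gamma\varphi,\varphi\rangle|\le\sum_g\sum_{Z\ni g}\frac{\|\varphi_{\gamma^{-1}Z}\|\,\|\varphi_Z\|}{|Z|}\le\sum_g\xi(\gamma^{-1}g)\xi(g)=\langle\lambda(\gamma)\xi,\xi\rangle.$$

The right side tends to zero as $\gamma\to\infty$, which gives mixing.

Now take $\varphi=1_{\{o\in U\}}-p$. Then $\|\varphi\|^2\le p$ and $\mathbb P(o,s_i\in U)=p^2+\langle s_i\varphi,\varphi\rangle$. Average over $i$ and use (1). ∎

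Let $X=\Phi(Y,B)$ be a finite-valued equivariant function of a probability-preserving action $Y$ and an independent i.i.d. family $B=(B_g)$. The action $Y$ may be trivial. Take an independent copy $B'$ of $B$ and independent uniform variables $\eta_g\in(0,1)$. Define $B^t$ by replacing $B_g$ with $B'_g$ wherever $\eta_g<t$. Put

$$X^t=\Phi(Y,B^t),\qquad\theta(t)=\mathbb P(X^0_o\ne X^t_o).\tag{2}$$

Each $X^t$ has the law of $X$. Given $Y$, the processes $X^0$ and $X^1$ are independent and identically distributed.

**Lemma 2.** *The function $\theta$ is continuous on $[0,1]$, and $\theta(0)=0$.*

*Proof.* Given $\delta>0$, approximate $\Phi(Y,B)_o$, with error probability at most $\delta$, by a function of $Y$ and $B|_W$ for some finite $W$. Then

$$|\theta(s)-\theta(t)|\le\mathbb P(X_o^s\ne X_o^t)\le2\delta+|W|\,|s-t|.\qquad∎$$

## 3. The process

### Labels and checks

Put $K=\lfloor D/4\rfloor$ and $m=\lfloor K/20\rfloor$. Then $m\ge D/100$.

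Choose a prime $r\ge2D$. In case (T), also require $r$ to exceed the size of a ball of radius $4k$ in $T_d$. Let $\mathbb F$ be the field with $r^5$ elements, and fix $\omega\in\mathbb F\setminus\mathbb F_r$.

Let $P_j$ be the space of polynomials over $\mathbb F$ of degree less than $j$. Let $\mathcal Q$ be the space of polynomials over $\mathbb F_r$ of degree less than $D$. Since $D+1<5K$, we can fix an injection

$$J:\mathbb F_r\times\mathcal Q\to P_K\setminus\{0\}.$$

The alphabet is $\mathcal A=\mathbb F_r\times\mathcal Q\times P_K$. To a label $(c,a,x)$ associate the polynomial

$$p(z)=x(z)+z^KJ(c,a)(z).$$

These polynomials are nonzero and have degree less than $D/2$. Distinct labels give distinct polynomials. We call $c$ the *colour* of the label.

A *network* is a finite or countable directed multigraph, with loops allowed, having the following structure.

- Every vertex has in-degree at most $D$, and out-degree $D$ or $0$. The vertices of out-degree $D$ are called *check vertices*.
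- Each edge $e$, from $e^-$ to $e^+$, has an *out-name* $y_e\in\mathbb F_r$ and an *in-name* $z_e\in\mathbb F_r$.
- The edges leaving a vertex have distinct out-names. The edges entering a vertex have distinct in-names.

Given labels $(c_v,a_v,x_v)$ with polynomials $p_v$, give each edge the nonzero weight $w_e=\omega+a_{e^-}(y_e)$. The *check at $u$* is the condition

$$\sum_{e:\,e^-=u}w_e\,f(y_e)\,p_{e^+}(z_e)=0\qquad\text{for all }f\in P_m.\tag{3}$$

The network on $\Gamma$ has one edge $u\to us_i$ for each $u$ and $i$. Its colours and names are as follows.

**(G)** All colours are $0$. Both names of the edge $u\to us_i$ equal $i$.

**(T)** Take i.i.d. uniform variables $\tau_v\in[0,1]$. Give $v$ the least colour in $\{0,\dots,r-1\}$ not used by a vertex within distance $4k$ that has a smaller $\tau$-value. Set $y_e=c_{e^+}$ and $z_e=c_{e^-}$.

In case (T), distances refer to the original $d$-regular graph. The probability that a $\tau$-decreasing chain of $j$ steps, each of length at most $4k$, starts at a given vertex is at most $r^j/j!$. So each colour is almost surely well defined and determined by a finite neighbourhood. The same colouring rule works on any $d$-regular graph.

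### Linear combinations of checks

Fix a network on $V$, together with $c$ and $a$. The checks are affine equations in $x\in P_K^V$.

Let $\mathcal F=\bigoplus_{v\in V}P_K^*$ be the space of linear functionals depending on finitely many coordinates of $x$. Its algebraic dual is $P_K^V$. For a finitely supported family $b=(b_u)$ of elements of $P_m$, indexed by check vertices, define $Lb\in\mathcal F$ and $\kappa(b)\in\mathbb F$ by

$$(Lb)(x)=\sum_ew_e\,b_{e^-}(y_e)\,x_{e^+}(z_e),$$

$$\kappa(b)=-\sum_ew_e\,b_{e^-}(y_e)\,z_e^K\,J(c_{e^+},a_{e^+})(z_e).$$

The checks say exactly that $(Lb)(x)=\kappa(b)$ for all $b$.

Call two check vertices *adjacent* if they have a common out-neighbour. Call $b$ *connected* if its support is connected in this sense. Write $N(b)$ for the set of out-neighbours of $\operatorname{supp}b$. Every $b$ is the sum of its connected components $b^i$. The sets $N(b^i)$ are pairwise disjoint, and $\operatorname{supp}Lb^i\subset N(b^i)$.

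Call an edge $e$ *active* if $b_{e^-}(y_e)\ne0$. We use two elementary facts.

- **(a)** At least $D/2$ active edges leave each vertex of $\operatorname{supp}b$, because a nonzero $b_u$ has fewer than $m$ roots.
- **(b)** Evaluations at $K$ distinct points are linearly independent on $P_K$. In particular, a vertex receiving between $1$ and $K$ active edges lies in $\operatorname{supp}Lb$.

**Lemma 3.** *On $\Gamma$, the map $L$ is injective for every $a$.*

*Proof.* Suppose $b\ne0$ and $Lb=0$. Let $A=\operatorname{supp}b$, let $A'$ be the set of heads of active edges, and let $E$ be the number of active edges. By (a) and (b),

$$E\ge D|A|/2,\qquad E\ge(K+1)|A'|\ge D|A'|/4.$$

The left and right regular representations are unitarily equivalent, so (1) gives $E\le\rho D\sqrt{|A||A'|}$. Hence $\rho^2\ge1/8$, a contradiction. ∎

The next lemma needs no expansion hypothesis. This is what allows arbitrary finite approximations.

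**Lemma 4.** *Fix any network and choose the $a_v$ independently and uniformly from $\mathcal Q$. For every check vertex $u$ and all integers $j,\ell\ge0$,*

$$\mathbb P\big(\exists\text{ connected }b:\ u\in\operatorname{supp}b,\ |\operatorname{supp}b|>\ell,\ |\operatorname{supp}Lb|\le j\big)\le r^{Kj}2^{-\ell}.$$

*Proof.* The values of a uniform element of $\mathcal Q$ at $D$ distinct points are independent and uniform. So the weights $w_e$ are independent, and each is uniform on a set of size $r$.

Fix $b$ with $|\operatorname{supp}b|=h$. By (a), at least $\lceil h/2\rceil$ vertices receive an active edge. Fix exactly that many of them. For each such vertex $v$,

$$\mathbb P(v\notin\operatorname{supp}Lb)\le r^{-K}.$$

Indeed, by (b) the event is impossible if $v$ receives at most $K$ active edges. Otherwise choose $K$ of these edges. Given all other weights, (b) shows that at most one choice of these $K$ weights realizes the event.

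The events for different $v$ involve disjoint sets of weights, so they are independent. A union bound over the set of vertices at which they occur gives

$$\mathbb P(|\operatorname{supp}Lb|\le j)\le2^h\,r^{-K(h/2-j)}.$$

The adjacency graph of check vertices has degree at most $D^2$. A connected set of size $h$ containing $u$ is the range of a walk from $u$ of length $2(h-1)$, so there are at most $D^{4h}$ such sets. Each supports at most $r^{5mh}\le r^{Kh/4}$ families $b$. The contribution of size $h$ is therefore at most

$$r^{Kj}\big(2D^4r^{-K/4}\big)^h\le r^{Kj}2^{-h},$$

since $r\ge2D$ and $K\ge100$. Sum over $h>\ell$. ∎

### The measure

On $\Gamma$, let $\zeta=(\tau_v,a_v)_{v\in\Gamma}$ be i.i.d. and uniform on $[0,1]\times\mathcal Q$. It determines the colours, names and weights. In case (G), $\tau$ is not used.

By Lemma 3, $Lb\mapsto\kappa(b)$ is a well-defined linear functional on $\operatorname{Im}L$. Its linear extensions to $\mathcal F$ are exactly the solutions $x$ of all checks. So the solutions form a nonempty coset of the compact group $(\operatorname{Im}L)^\perp\subset P_K^\Gamma$.

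Given $\zeta$, sample $x$ from the Haar probability measure on this coset. **Let $\mu$ be the law of $(c_v,a_v,x_v)_{v\in\Gamma}$.**

Fix a nontrivial additive character $\chi$ of $\mathbb F$. The characters of $P_K^\Gamma$ are the functions $\chi\circ f$ with $f\in\mathcal F$. A functional vanishes on $(\operatorname{Im}L)^\perp$ exactly when it lies in $\operatorname{Im}L$. Hence

$$\mathbb E[\chi(f(x))\mid\zeta]=\begin{cases}\chi(\kappa(b))&\text{if }f=Lb,\\0&\text{if }f\notin\operatorname{Im}L.\end{cases}\tag{4}$$

In particular, the conditional law of $x$ depends measurably on $\zeta$. The construction is equivariant, so $\mu$ is $\Gamma$-invariant. In case (T) it uses only the tree metric, so $\mu$ is $\operatorname{Aut}(T_d)$-invariant.

**Lemma 5.** *The action of $\Gamma$ on the pairs $(\zeta,x)$ is localized. In particular, $\mu$ is mixing.*

*Proof.* Apply Lemma 4 conditionally on $\tau$. Almost surely, for every $u$ and $j$, there are only finitely many connected $b$ with $u\in\operatorname{supp}b$ and $|\operatorname{supp}Lb|\le j$. Fix such a $\zeta$.

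We claim that each nonzero coset of $\operatorname{Im}L$ in $\mathcal F$ has only finitely many elements of minimum support size. Fix one such element $f$, with support size $j$. Let $f'=f+Lb$ be another, and let $b^i$ be a component of $b$.

If $N(b^i)$ missed $\operatorname{supp}f$, then the part of $f'$ supported on $N(b^i)$ would be $Lb^i$, which is nonzero by Lemma 3. Then $f'-Lb^i$ would have smaller support than $f'$, which is impossible. So $\operatorname{supp}b^i$ contains an in-neighbour of $\operatorname{supp}f$. Also $|\operatorname{supp}Lb^i|\le2j$. There are only finitely many such components, which proves the claim.

For $f\notin\operatorname{Im}L$, let $Z(\zeta,f)$ be the union of the supports of the minimum-support elements of $f+\operatorname{Im}L$. This set is finite and nonempty. It depends on $f$ only through its coset, and it depends measurably and equivariantly on $(\zeta,f)$.

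Let $\mathcal H'_Z$ be the closed span of the functions $\psi(\zeta)\chi(f(x))$, where $f\in\mathcal F$ and $\psi$ is bounded and vanishes outside the event

$$\{f\notin\operatorname{Im}L,\ Z(\zeta,f)=Z\}.$$

By (4), the spaces $\mathcal H'_Z$ are mutually orthogonal and orthogonal to $L^2(\zeta)$. Together with $L^2(\zeta)$ they span $L^2(\zeta,x)$, because $\chi(f(x))$ is a function of $\zeta$ on the event $f\in\operatorname{Im}L$. They also satisfy $\gamma\mathcal H'_Z=\mathcal H'_{\gamma Z}$. Adding the decomposition of the Bernoulli shift $\zeta$ finishes the proof. ∎

## 4. Models on every finite approximation

We define finite networks as follows.

**(G)** Let $\Sigma$ be any sofic approximation. On $V_n$, use the edges $u\to u\cdot s_i$, with both names equal to $i$. All colours are $0$.

**(T)** Let $G_n$ be any finite $d$-regular graphs converging locally to $T_d$, with vertex sets $V_n$. Colour them by the random greedy rule above. A vertex is a check vertex if its sphere of radius $k$ has $D$ elements, and its edges go to that sphere. The names are $y_e=c_{e^+}$ and $z_e=c_{e^-}$. The empirical measure of a labelling is the law of its pullback under a uniformly random covering map $T_d\to G_n$, with $o$ sent to a uniform vertex.

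In both cases choose the $a_v$ independently and uniformly. Put

$$R=\bigcup\{\operatorname{supp}b:\ Lb=0\}.$$

The map $L$ is injective on families supported outside $R$. So the checks outside $R$ have a common solution. Choose $x$ uniformly among these solutions. Formula (4) then holds in the finite network, with $L$ restricted to families supported outside $R$.

**Proposition 6.** *The empirical measure of the random labelling $(c,a,x)\in\mathcal A^{V_n}$ converges in probability to $\mu$.*

*Proof.* Let $v\in V_n$ be uniform. For every finite $Q\subset\Gamma$ containing $o$, we can couple the finite and infinite data so that the following holds with probability tending to $1$. The set $Q$ is identified with a subset of $V_n$, with $o$ sent to $v$, and the identification preserves $c$, $a$, all edges at vertices of $Q$, and their names.

In case (G) the identification is $g\mapsto v\cdot g$. In case (T) it is the covering map, and we use that each colour is determined by a finite neighbourhood. In both cases the map is independent of $a$.

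*Step 1: $R$ is small.* If $v\in R$, then $v$ lies in the support of a connected $b$ with $Lb=0$. Fix $\ell$. Take $Q$ to contain every connected set of size at most $\ell$ containing $o$, together with its out-neighbours.

On the coupling event, a $b$ with support size at most $\ell$ would transfer to $\Gamma$, contrary to Lemma 3. By Lemma 4, a larger $b$ exists with probability at most $2^{-\ell}$. Since $\ell$ is arbitrary, $\mathbb E|R|=o(|V_n|)$.

For fixed $Q$, each vertex of $V_n$ can lie in the copy of $Q$ for only boundedly many roots $v$. So the probability that this copy meets $R$ tends to zero.

*Step 2: the mean empirical measure converges.* Fix a finite $W\subset\Gamma$ and an integer $\ell$. Call $b$ *short* if each of its components $b^i$ satisfies

$$|\operatorname{supp}b^i|\le\ell\quad\text{and}\quad N(b^i)\cap W\ne\emptyset.$$

Suppose that, in either network, $f=Lb$ is supported in $W$. A component with $N(b^i)\cap W=\emptyset$ has $Lb^i=0$ and can be discarded. Each remaining component has $\operatorname{supp}Lb^i\subset W$, and its support contains one of the at most $D|W|$ in-neighbours of $W$. By Lemma 4, outside an event of probability at most

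$$\delta_\ell=D|W|\,r^{K|W|}2^{-\ell}$$

in each network, the remaining family is short for every such $f$ and $b$.

Take $Q$ to contain $W$, the supports of all short families on $\Gamma$, and their out-neighbours. On the coupling event, the short families in the two networks correspond, with the same $Lb$ and $\kappa(b)$. By Step 1, with probability tending to $1$ their supports avoid $R$.

Formula (4) now shows that the two conditional laws of $x|_W$ coincide with probability at least $1-2\delta_\ell-o(1)$. Let $n\to\infty$ and then $\ell\to\infty$. The mean empirical measure converges to $\mu$.

*Step 3: concentration.* Any subsequential limit in distribution of the empirical measures is a random $\Gamma$-invariant measure with mean $\mu$. By Lemma 5, $\mu$ is ergodic, so it is an extreme point of the set of invariant measures. The random limit therefore equals $\mu$ almost surely. ∎

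## 5. A gap between solutions

Now consider arbitrary labellings $X\in\mathcal A^\Gamma$. In case (T), the edge names are computed from the colours of $X$.

Call $u$ *valid* for $X$ if the check (3) holds at $u$ and, in case (T), the colours in the ball of radius $2k$ about $u$ are distinct. Validity depends on finitely many labels. Under $\mu$, all vertices are almost surely valid.

**Proposition 7.** *Suppose the pair $(X,X')$ is a factor of a localized action, and each of $X,X'$ is invalid at $o$ with probability at most $\varepsilon$. Put $\theta=\mathbb P(X_o\ne X'_o)$. If $\theta\le10^{-6}$, then $\theta\le28\varepsilon$.*

*Proof.* Define three random sets.

- $S$ is the set of vertices where $X$ and $X'$ differ.
- $I$ is the set of vertices that are invalid for $X$ or for $X'$.
- $M$ is the set of vertices with more than $m/2$ outgoing edges ending in $S$.

Their densities are $\theta$, at most $2\varepsilon$, and at most $2D\theta/m\le200\theta$, respectively. Put $U=S\cup M$. Its density is at most $201\theta$.

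For $u\notin I$, define $\Psi_u:\mathbb F_r\to\mathbb F$ by $\Psi_u(y_e)=p_{e^+}(z_e)$ for the edges $e$ leaving $u$, and by $\Psi_u=0$ elsewhere. Define $\Psi'_u$ from $X'$ in the same way.

*Claim 1. If $u\notin U\cup I$, then $\Psi_u=\Psi'_u$.*

The vertex $u$ has the same label in $X$ and $X'$. An edge from $u$ to a vertex outside $S$ has the same names and the same value in both labellings. There are at most $m/2$ other edges leaving $u$, and each has one out-name in each labelling. So $\Psi_u-\Psi'_u$ is supported on at most $m$ points.

Subtracting the two checks gives

$$\sum_{y\in\mathbb F_r}(\omega+a_u(y))\,f(y)\,(\Psi_u-\Psi'_u)(y)=0\qquad\text{for all }f\in P_m.$$

An element of $P_m$ can take arbitrary values at $m$ points, and $\omega+a_u(y)\ne0$. This proves Claim 1.

*Claim 2. Every $v\in S\setminus I$ receives at least $D/6$ edges from $U\cup I$.*

We count the edges $e$ entering $v$ whose tail $u$ is outside $U\cup I$. Their in-names $z_e$ are distinct and are the same in both labellings.

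Suppose first that we are in case (G), or in case (T) with $c_v=c'_v$. Then the out-name of $e$ is also the same in both labellings. By Claim 1, $z_e$ is a root of the nonzero polynomial $p_v-p'_v$. So there are at most $D/2$ such edges.

Now suppose that we are in case (T) with $c_v\ne c'_v$. Since $p_v\ne0$, at most $D/2$ of the edges have $p_v(z_e)=0$. For each of the others,

$$\Psi'_u(c_v)=\Psi_u(c_v)=p_v(z_e)\ne0.$$

So $u$ is at distance $k$ from a vertex $v'$ with $c'_{v'}=c_v$. This vertex differs from $v$ and lies within distance $2k$ of $v$. Since $v$ is valid for $X'$, there is only one such vertex, and it is the same for all these edges.

Each such $u$ is equidistant from $v$ and $v'$. It therefore lies in the branch of the tree at $v$ that contains $v'$. That branch has $D/d\le D/3$ vertices at distance $k$ from $v$. In total there are at most $D/2+D/3=5D/6$ edges, which proves Claim 2.

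Apply Claim 2 at $v=o$ and take expectations. By invariance and Lemma 1,

$$\frac{\theta-2\varepsilon}{6}\le\frac1D\sum_i\mathbb P(o\in S,\ s_i^{-1}\in U\cup I)\le201\theta(\rho+201\theta)+2\varepsilon.$$

If $\theta\le10^{-6}$, then $201(\rho+201\theta)<1/12$. Hence $\theta/12\le7\varepsilon/3$, that is, $\theta\le28\varepsilon$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Use case (G). The action is mixing by Lemma 5. It is essentially free because it factors onto the nontrivial Bernoulli shift $(a_v)$.

*Part 1.* Proposition 6 gives labellings whose empirical measures converge to $\mu$. Since $a$ is uniform, each individual labelling has probability at most $r^{-D|V_n|}$. So every neighbourhood of $\mu$ contains the empirical measures of at least $(1-o(1))r^{D|V_n|}$ labellings. Thus

$$h_\Sigma(\mu)\ge D\log r>0.$$

*Part 2.* Consider the laws of processes $X$ satisfying

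$$\varepsilon:=\mathbb P(o\text{ is invalid})<10^{-8},\qquad\max_{\alpha\in\mathcal A}\mathbb P(X_o=\alpha)<\tfrac12.\tag{5}$$

They form a weak neighbourhood of $\mu$. Suppose that a factor of i.i.d. $X$ satisfies (5), and form the interpolation (2) with $Y$ trivial.

Each pair $(X^0,X^t)$ is a factor of a Bernoulli shift. By Proposition 7, $\theta(t)$ never lies in the nonempty interval $(28\varepsilon,10^{-6}]$. By Lemma 2, $\theta(1)\le28\varepsilon$. But $X^0$ and $X^1$ are independent, so

$$\theta(1)=1-\sum_\alpha\mathbb P(X_o=\alpha)^2>\tfrac12.$$

This is a contradiction.

*Part 3.* Suppose $(\mathcal A^\Gamma,\mu)\cong Y\times Y'$, where $Y'$ is a factor of an i.i.d. family $B$. Then a process with law $\mu$ can be written as $X=\Phi(Y,B)$, with $B$ independent of $Y$. Form the interpolation (2).

The action $Y$ is a factor of $\mu$. By Lemma 5, each pair $(X^0,X^t)$ is therefore a factor of the product of a localized action and a Bernoulli shift. This product is localized, so Proposition 7 applies with $\varepsilon=0$. It gives $\theta(t)\notin(0,10^{-6}]$ for all $t$. By Lemma 2, $\theta(1)=0$.

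Thus two conditionally independent copies of $X$ given $Y$ agree almost surely, so $X$ is a function of $Y$. Then $Y'$ is both a function of $Y$ and independent of $Y$. Hence $Y'$ is trivial. ∎

**Proof of Corollary 1.** A nontrivial Bernoulli shift of an infinite group is essentially free. So finite labelled graphs converging locally-globally to it form a sofic approximation. By Theorem A(1), they have colourings whose neighbourhood statistics converge to those of $\mu$. Local-global convergence would approximate these statistics by measurable colourings of the Bernoulli shift. This contradicts Theorem A(2). ∎

**Proof of Corollary 2.** For amenable groups, sofic entropy equals Kolmogorov–Sinai entropy [Bow2], and the weak Pinsker property is Austin's theorem [Aus].

For nonamenable $\Gamma$, take $\mu$ from Theorem A. In any decomposition of $\mu$ as a product of an action $Y$ and a Bernoulli shift, the Bernoulli shift is trivial. So $h_\Sigma(Y)=h_\Sigma(\mu)\ge D\log r$, and the weak Pinsker property fails. ∎

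Rokhlin entropy is at least sofic entropy. So on every nonamenable sofic group, the same action also fails the weak Pinsker property for Rokhlin entropy.

**Proof of Theorem B.** Use case (T). The measure $\mu$ is $\operatorname{Aut}(T_d)$-invariant, and it is universal by Proposition 6.

The proof of Theorem A(2) applies unchanged and shows that no $\Gamma$-factor of i.i.d. satisfies (5). Every $\operatorname{Aut}(T_d)$-factor is a $\Gamma$-factor, so $\mu$ is not a weak limit of factors of i.i.d. on $T_d$. The last assertion follows as in Corollary 1. ∎

## 7. An elementary example in odd degree

The Lights Out puzzle on a graph asks for $x:V\to\mathbb F_2$ with

$$x_u+\sum_{v\sim u}x_v=1\qquad\text{for every }u.\tag{6}$$

It is solvable on every finite simple graph [Sut]. Indeed, let $A$ be the adjacency matrix. If $(I+A)y=0$, then $0=y^{\mathsf T}(I+A)y=\sum_vy_v$. So the all-ones vector is orthogonal to the kernel of the symmetric matrix $I+A$, and hence lies in its image.

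**Theorem C.** *Let $d\ge3$ be odd, and put $\theta_d=\exp(-4d(d+1))/(d+1)$. Every $\mathbb F_2$-valued $\operatorname{Aut}(T_d)$-factor of i.i.d. violates (6) at a given vertex with probability at least $\theta_d/4$.*

*Proof.* We use the edge–vertex entropy inequality [BS], which is the case $k=1$ of [GH, Theorem 1]. It says that a finite-valued factor of i.i.d. $\Xi$ satisfies $I(\Xi_o;\Xi_v)\le\frac2dH(\Xi_o)$ for $v\sim o$.

Apply it to the indicator of a factor of i.i.d. set $U$ of density $p\in(0,1)$; compare [CHV]. Put $\beta=\mathbb P(v\in U\mid o\in U)$. Write the mutual information as an average of relative entropies and keep only the term for $o\in U$. With natural logarithms, this gives

$$I(\Xi_o;\Xi_v)\ge p\big(\beta\log(1/p)-\log2\big).$$

Also $H(\Xi_o)\le p(\log(1/p)+1)$. Let $\deg_U(o)$ be the number of neighbours of $o$ in $U$. Then

$$\mathbb E\big[1_{\{o\in U\}}\deg_U(o)\big]=dp\beta\le2p+\frac{2dp}{\log(1/p)}.\tag{7}$$

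Suppose that a factor of i.i.d. $X$ violates (6) with probability $\varepsilon<\theta_d/4$. Form the interpolation (2). Let $S$ be the set where $X^0$ and $X^t$ differ, and suppose its density $\theta=\theta(t)$ lies in $(0,\theta_d]$. Let $U$ consist of $S$ and its neighbours. Its density satisfies $p\le(d+1)\theta$.

A vertex of $S$ has $d\ge3$ neighbours in $U$. A vertex of $U\setminus S$ has at least one neighbour in $S$. It has at least two if its equation holds for both labellings. So the left side of (7) is at least $2p+\theta-2\varepsilon$.

Since $\log(1/p)\ge4d(d+1)$, inequality (7) gives $\theta-2\varepsilon\le\theta/2$. Thus $\theta(t)$ never lies in $(4\varepsilon,\theta_d]$, and Lemma 2 gives $\theta(1)\le4\varepsilon$.

As $X^0$ and $X^1$ are independent, some $\alpha\in\mathbb F_2$ satisfies $\mathbb P(X_o\ne\alpha)\le4\varepsilon$. So $X$ is constant on $o$ and its neighbours with probability at least $1-4(d+1)\varepsilon>1/2$. On this event (6) fails at $o$, because $d+1$ is even. This contradicts $\varepsilon<\theta_d/4$. ∎
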